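\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Gh}{\widehat{\mathcal{G}}}
\newcommand{\Bd}{\mathcal{B}_n}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title{A Characterization of the Boundary Currents\\ of Hitchin Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
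A degenerating sequence of Hitchin representations of a closed surface group into $\SL_n\R$ gives rise to $n-1$ oriented geodesic currents. For every $n$, we determine which currents and which length functions occur. The conditions are a family of linear inequalities of majorization type and a complementarity condition. For currents without atoms they can be read from the length function, and complementarity becomes one quadratic equation, which for $n=2$ is Bonahon's $i(\mu,\mu)=0$. For multicurves they become a linear system in finitely many unknowns.
\end{abstract}

\tableofcontents

\section{Introduction}
Fix a closed oriented surface $S$ of genus at least $2$, with fundamental group $\Gamma$. In Bonahon's account \cite{Bon88} of the Thurston compactification, the boundary of Teichm\"uller space is cut out of the projective geodesic currents by the equation $i(\mu,\mu)=0$. Half of this statement is a restriction on limits of hyperbolic structures. The other half says that every current obeying the restriction is a limit. We prove a statement of this kind, with both halves, for the Hitchin components $\Hit^n(S)$ \cite{Hit92}.

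A Hitchin representation has one current for each fundamental weight \cite{Lab07,MZ19}, and so does a limit of such representations \cite{BIPP23,Fla22}. Reid \cite{Rei25} developed the theory for oriented currents and showed that limits of the first current have tropical rank $n$. He asked whether this condition is sufficient, and whether the boundary multicurves can be characterized. His paper is our starting point, although our conditions involve all $n-1$ currents together.

Particular families of boundary points were computed in \cite{Par15,Mar19,LTW22,Rei23}. All boundary points come from positive representations over real closed fields \cite{BIPP23,Fla22}, in line with the higher laminations of \cite{FG06,Le16}. Those descriptions begin with a representation or with coordinates, whereas ours begins with the currents. The related problem of recognizing the symmetric length functions that come from an arbitrary current is treated in \cite{MGT26}.

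\subsection{Weyl chamber length compactification}
Let $\fa=\{a\in\R^n:\sum a_i=0\}$ and $[k]=\{1,\dots,k\}$. For $I\subset[n]$ and $1\le k<n$, put
\[a_I=\sum_{i\in I}a_i,\qquad \omega_k a=a_{[k]},\qquad \alpha_ka=a_k-a_{k+1},\qquad \iota a=-(a_n,\dots,a_1).\]
The coroots are $\alpha_k^\vee=e_k-e_{k+1}$. We call $a$ dominant if all $\alpha_ka\geq0$. If $|I|=k$, there are integers $m_j(I)\ge0$ with
\[\omega_ka-a_I=\sum_j m_j(I)\,\alpha_ja.\]

For $\rho\in\Hit^n(S)$, let $l_\rho(\gamma)\in\fa$ list the logarithms of the moduli of the eigenvalues of $\rho(\gamma)$ in decreasing order. Let $\Bd$ be the set of non-zero pointwise limits
\[l=\lim l_{\rho_i}/R_i,\qquad \rho_i\in \Hit^n(S),\quad R_i\to\infty.\]
Its projectivization is the boundary of Parreau's Weyl chamber length compactification \cite{Par12}. The functions $\omega_1l$ make up the spectral radius boundary.

\subsection{Potentials and rate functions}
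Let $\G$ be the space of geodesics, that is, of pairs of distinct points of the circle $\partial\Gamma$. We write the forward endpoint first, so the axis of $\gamma$ is $(\gamma^+,\gamma^-)$. A current is a $\Gamma$-invariant Radon measure on $\G$.

Let $Z\subset\partial\Gamma$ be the set of points with trivial stabilizer. To make room for atoms, split each $t\notin Z$ into two adjacent points $t^-<t^+$, and put $t^\pm=t$ for $t\in Z$. This gives a compact cyclically ordered set $C$ in which $Z$ is dense. Let $\Gh\subset C\times C$ be the preimage of $\G$. The \textbf{sides} of $(t,r)\in\G$ are its lifts $(t^-,r^+)$ and $(t^+,r^-)$.

A \textbf{box} is a product $B=[x,x']\times[y',y]\subset\Gh$ of closed arcs, possibly degenerate. Its \textbf{nested corners} are $g=(x,y)$ and $g'=(x',y')$, and we write $g\le g'$. Its \textbf{crossing corners} are $s=(x',y)$ and $s'=(x,y')$. The mass of $B$ under a current is the mass of the geodesics all of whose lifts lie in $B$.

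\begin{definition}
A \textbf{potential} consists of continuous maps $h:\Gh\to\fa$ and $\sigma:\Gamma\times C\to\fa$, and currents $\mu_1,\dots,\mu_{n-1}$, such that
\begin{gather*}
h(y,x)=\iota h(x,y),\qquad \sigma(\gamma\eta,x)=\sigma(\gamma,\eta x)+\sigma(\eta,x),\\
h(\gamma x,\gamma y)=h(x,y)-\sigma(\gamma,x)-\iota\sigma(\gamma,y),
\end{gather*}
and, for every box,
\begin{equation}\label{box}
h(s)+h(s')-h(g)-h(g')=\mu(B):=\sum_k\mu_k(B)\alpha_k^\vee.
\end{equation}
Its \textbf{period function} is $l(\gamma)=\sigma(\gamma,x)$, where $x$ is either lift of $\gamma^+$.
\end{definition}

These are vector valued versions of the potentials of equivariant bundles with positive taxi connection in \cite{Rei25}. The periods determine the currents, and $\mu_{n-k}$ is the reverse of $\mu_k$.

\begin{definition}
\textbf{Densities} for a potential are upper semicontinuous functions $\varphi_1,\dots,\varphi_{n-1}:C\to[-\infty,\infty)$, none identically $-\infty$, with $\varphi_k(\gamma x)=\varphi_k(x)-\alpha_k\sigma(\gamma,x)$. They define $\Gamma$-invariant functions
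\[D_k(x,y)=\alpha_kh(x,y)-\varphi_k(x)-\varphi_{n-k}(y).\]
We call $D=(D_1,\dots,D_{n-1})$ a \textbf{rate function} if the following hold.
\begin{itemize}
\item[(M)] For every box $B$, either crossing corner $s$ of $B$, and every $I\subset[n]$,
\[\sum_j m_j(I)D_j(s)+\mu(B)_I\ \ge\ 0\qquad(\text{where }0\cdot\infty=0).\]
\item[(S)] For each $k$, $D_k$ vanishes on both sides of $\mu_k$-almost every geodesic.
\end{itemize}
\end{definition}

Degenerate boxes show that (M) implies $D_k\ge0$. When all $D_k(s)$ are finite, regard $D(s)$ as the vector in $\fa$ with these simple roots. Then (M) says that $D(s)-\mu(B)$ lies in the convex hull of the permutations of $D(s)$.

\begin{theorem}\label{main}
Let $n\ge2$. A non-zero function $l:\Gamma\to\fa$ belongs to $\Bd$ if and only if it is the period function of a potential which has a rate function. In that case $l=\lim_{R\to\infty} l_{\rho_R}/R$ for a continuous path $\rho_R$ in $\Hit^n(S)$.
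\end{theorem}

Necessity is Lemma \ref{necessity}. Sufficiency follows from Lemmas \ref{flat} and \ref{realize}. The currents $\mu_k$ are the limits of the rescaled currents of the representations, so the currents $\mu_1$ in Theorem \ref{main} are exactly the boundary currents studied in \cite{Rei25}.

\subsection{The light cone and multicurves}
If the currents have no atoms, the densities can be eliminated. In this case $l$ extends to a continuous linear function on currents (Section \ref{eliminate}). For $g\in\G$, put
\[\Delta_k(g)=\liminf \alpha_kl(\gamma),\]
where the axis of $\gamma$ tends to $g$ and its length in a fixed hyperbolic metric tends to infinity.

\begin{theorem}\label{cone}
Let $l\neq0$ be the period function of a potential whose currents have no atoms. Then $l\in\Bd$ if and only if $l$ takes dominant values, the functions $\Delta_k$ satisfy the inequalities \textup{(M)}, and
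\begin{equation}\label{quadric}
\sum_{k=1}^{n-1}\alpha_kl(\mu_k)=0.
\end{equation}
\end{theorem}

The currents depend linearly on $l$. So \eqref{quadric} is a quadratic equation, while the other conditions define a convex cone. For $n=2$ the left side of \eqref{quadric} is a positive multiple of $i(\mu,\mu)$.

At the other extreme, suppose that the $\mu_k$ are weighted multicurves. An atom $c=(t,r)$ has a box $[t^-,t^+]\times[r^-,r^+]$, with crossing corners $s_c,s'_c$. Let $L_c=\{k:\mu_k(c)>0\}$, and let $k\mapsto k^c$ reverse each maximal string of consecutive integers in $L_c$.

\begin{theorem}\label{multi}
Non-zero weighted multicurves $\mu_1,\dots,\mu_{n-1}$ are the currents of a point of $\Bd$ if and only if they are the currents of a potential for which one can choose real numbers $\varphi_k(t^\pm)$, indexed by the atoms $(t,r)$ of $\mu_k$ and transforming like densities, such that
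\begin{enumerate}
\item $D_k\ge0$ wherever it is defined,
\item $D_k=0$ on both sides of each atom $c$ of $\mu_k$, and
\item $D_k(s_c)=D_{k^c}(s'_c)$ for each atom $c$ of $\mu_k$.
\end{enumerate}
\end{theorem}

By equivariance, there are only two unknowns for each component of each $\mu_k$.

\subsection{Heuristic description of rate functions}
This subsection is motivation only. For a smooth Frenet curve of flags, the current $\mu_k$ has density $q_k(x)q_{n-k}(y)e^{-\alpha_kh(x,y)}$ for some functions $q_k$. Together with \eqref{box}, this is the two dimensional Toda equation; see \cite{GM93}. Replace $h$ by $Rh$ and $q_k$ by $e^{R\varphi_k}$. The density becomes $e^{-RD_k}$, so one expects $D_k\ge0$, with equality on the support of $\mu_k$.

This is a wave equation with the walls of the Weyl chamber as obstacle. Solutions of such problems can bounce inelastically \cite{Sch80}. Condition (M) forces every bounce to be given by an element of the Weyl group. We show that a certain max-plus connection on $\Gh$ is then flat, develop it into configurations of flags, and glue these into representations.

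The connection is a form of the tropical limit of total positivity \cite{BFZ96}, close to the path transformations of \cite{BBO05}. The gluing adapts the infinite products of Bonahon and Dreyer \cite{BD17}. The densities in the proof of Theorem \ref{cone} are built as in Rockafellar's theorem on cyclic monotonicity \cite{Roc66} and Ma\~n\'e's action potential \cite{Man97}.

\subsection{Future directions}
We leave three questions open.
\begin{itemize}
\item Is there a criterion as simple as Theorem \ref{cone} when atoms are present?
\item Can $\mu_2,\dots,\mu_{n-2}$ be eliminated, leaving a condition on $\mu_1$ alone?
\item Conditions (M) and (S) make sense for every root system. Do they describe the Hitchin boundary for every split group?
\end{itemize}

\section{Transport matrices}
We write $|\mu|=\sum\mu_k$. The letter $K$ denotes constants depending only on $n$.

\subsection{First properties of potentials}
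We use a standard fact about currents. The geodesics with a given endpoint $t$ have mass zero, apart from the axis ending at $t$ if there is one. Otherwise, a compact set would contain infinitely many disjoint translates of a set of positive mass. In particular, almost every geodesic is an atom or has both endpoints in $Z$.

\textbf{Rescaling} by $f:C\to\fa$ adds $f(x)+\iota f(y)$ to $h$, adds $f(x)-f(\gamma x)$ to $\sigma$, and adds $\alpha_kf$ to $\varphi_k$. It does not change $l$, $\mu$ or $D$.

Let $x$ and $y$ be lifts of $\gamma^+$ and $\gamma^-$. Equivariance at $(x,y)$ gives $\sigma(\gamma,x)=-\iota\sigma(\gamma,y)$. So $l$ is well defined, and
\begin{equation}\label{cocycle}
\sigma(\gamma,z)=l(\gamma)+h(z,y)-h(\gamma z,y)
\end{equation}
whenever $z$ is not a lift of $\gamma^-$. If the axes of $\gamma$ and $\eta$ cross, it follows that $l(\gamma^N)+l(\eta^N)-l(\gamma^N\eta^N)$ tends to $\mu(B)$ for a box whose crossing corners lift the two axes. Hence periods determine currents, as in \cite[\S3.2]{Rei25}.

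\begin{lemma}\label{dominant}
If a potential has densities, then $l$ takes dominant values. If also $l\ne0$, then every $\mu_k$ is non-zero.
\end{lemma}
\begin{proof}
By equivariance, $\varphi_k$ is finite on a dense set. It is bounded above, and \eqref{cocycle} gives $\varphi_k(\gamma^Nz)=\varphi_k(z)-N\alpha_kl(\gamma)+O(1)$. So $\alpha_kl(\gamma)\ge0$. Comparing \eqref{cocycle} with the analogous formula at $x$ gives
\[l(\gamma)+\iota l(\gamma)=h(z,x)+h(\gamma z,y)-h(z,y)-h(\gamma z,x),\]
which is $\mu$ of a box. Every $\omega_k$ is positive on non-zero dominant vectors.
\end{proof}

\subsection{Positive configurations}
A \textbf{normed flag} is a complete flag $X$ in $\R^n$ with a norm on each $X^i/X^{i-1}$, the product of the norms being the standard volume. Transverse normed flags $X,Y$ determine, up to signs, a basis $b(X,Y)$ whose $i$th vector lies in $X^i\cap Y^{n-i+1}$ and has $X$-norm one. Let $h(X,Y)\in\fa$ list the logarithms of the $Y$-norms of these vectors. Then $\omega_kh(X,Y)=\log|X^k\wedge Y^{n-k}|$.

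Let $\xi$ be a map from a cyclically ordered set with at least three points to normed flags, positive in the sense of \cite{FG06}. We omit $\xi$ from the notation, and write $T(I,J)$ for the minors of a matrix $T$. A minor of a unitriangular matrix is non-trivial if it does not vanish identically on such matrices. We use the following facts from \cite[\S\S5--10]{FG06} and \cite{BFZ96}.

\begin{itemize}
\item[(P1)] The signs can be chosen, uniquely up to one sign for each basis, so that $b(g')=\pm b(g)T(g,g')$ with $T(g,g')$ totally non-negative whenever $g\le g'$. Then $b(y,x)=\pm b(x,y)e^{-h(x,y)}w$, where $w$ is antidiagonal with alternating entries $\pm1$. Moreover,
\[T((x,y),(x',y))=e^{-h(x,y)}E_y[x,x']e^{h(x',y)},\qquad T((x,y),(x,y'))=F_x[y',y],\]
with $E$ lower and $F$ upper unitriangular. On non-degenerate arcs their non-trivial minors are positive, so they are products of elementary bidiagonal matrices with positive parameters. Conversely, positivity of the matrices $E_y$ for one $y$ implies that $\xi$ is positive.
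\item[(P2)] The numbers $|X^a\wedge Y^b\wedge X'^c|$, with $a+b+c=n$ and $a,b,c<n$, are free positive coordinates on positive triples $(X,Y,X')$ up to isomorphism. The non-trivial minors of all matrices $E,F$ of the triple are subtraction-free rational functions of them.
\item[(P3)] Fix a point $y_0$. The coordinates of every triple are subtraction-free rational functions of the numbers $e^{\omega_kh(x,y_0)}$ and the non-trivial minors of the matrices $E_{y_0}[x,x']$.
\end{itemize}
A Hitchin representation has an equivariant positive flag map on $\partial\Gamma$, which sends $\gamma^+$ to the attracting flag of $\rho(\gamma)$ \cite{Lab06,FG06}.

Put $N_k=\{n-k+1,\dots,n\}$. The definitions give $F_x[y',y]_{k,k+1}=E_x[y',y]_{n-k+1,n-k}$ and
\begin{equation}\label{corner}
\log E_y[x,z](N_k,[k])=\omega_k\big(h(z,x)-h(z,y)-h(y,x)\big).
\end{equation}

\subsection{Max-plus transport}
Our max-plus matrices are indexed by subsets of $[n]$ and have entries in $[-\infty,\infty)$. Their product is $(\mathsf{AB})(I,J)=\max_{I'}(\mathsf A(I,I')+\mathsf B(I',J))$. Totally non-negative matrices $T_i$ \textbf{tend to} $\sT$ at scale $R_i$ if $R_i^{-1}\log T_i(I,J)\to\sT(I,J)$ for all $I,J$. By the Cauchy--Binet formula, this respects products.

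For $a\in\fa$, let $\langle a\rangle$ be diagonal with entries $a_I$. Let $\se_k(p)$ be the identity with an additional entry $p$ at $(I,J)$ whenever $J$ comes from $I$ by replacing $k+1$ with $k$. Let $\sff_k(p)$ be its transpose. One checks that
\begin{equation}\label{commute}
\se_k(p)\,\sff_j(q)=\sff_j(q)\,\se_k(p)\qquad\text{if } j\ne k\text{ or }p+q\le0.
\end{equation}
Conjugation by $\langle a\rangle$ subtracts $\alpha_ka$ from the parameter of $\se_k$ and adds it to that of $\sff_k$.

Now let $h$ be continuous and satisfy \eqref{box}, and let the $\varphi_k$ be upper semicontinuous. Define
\begin{align*}
\sE_y[x,x']&=\sup\ \prod_i\se_{k_i}\big(\varphi_{k_i}(t_i)-\alpha_{k_i}h(t_i,y)\big),& x\le t_1\le t_2\le\dots\le x',\\
\sV_x[y',y]&=\sup\ \prod_i\sff_{k_i}\big(\varphi_{n-k_i}(r_i)-\alpha_{k_i}h(x,r_i)\big),& y\ge r_1\ge r_2\ge\dots\ge y',\\
\sH_y[x,x']&=\langle-h(x,y)\rangle\,\sE_y[x,x']\,\langle h(x',y)\rangle.
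\end{align*}
The suprema are taken entrywise over all finite lists. We call $(k_i,t_i)$ a horizontal \textbf{jump} of type $k_i$, and $(k_i,r_i)$ a vertical one. An entry is the best weight of a path of subsets from $I$ to $J$, and such a path makes at most $n^2$ jumps. All three matrices are multiplicative under concatenation of arcs.

\begin{definition}
A box is \textbf{flat} if
\begin{equation}\label{flateq}
\sH_y[x,x']\,\sV_{x'}[y',y]=\sV_x[y',y]\,\sH_{y'}[x,x'].
\end{equation}
The left side is denoted $\sT(g,g')$. For $L\subset[n-1]$, the box is \textbf{$L$-flat} if \eqref{flateq} holds when only jumps with types in $L$ are allowed. Let $\delta_L(B)$ be the largest difference between corresponding entries of the two sides in that case.
\end{definition}

Moving across one cell at a time shows that $\delta_L$ is subadditive when a box is cut by a grid.

A \textbf{staircase} in $B$ is a monotone path from $g$ to $g'$ made of finitely many horizontal and vertical segments. A staircase with finitely many marked jumps defines a product, read in order along the path. A horizontal piece from $(t,r)$ to $(t',r)$ contributes $\langle h(t',r)-h(t,r)\rangle$, and a vertical piece contributes the identity. A jump at $(t,r)$ contributes $\se_k(\varphi_k(t))$ or $\sff_k(\varphi_{n-k}(r)-\alpha_kh(t,r))$. The two sides of \eqref{flateq} are suprema of such products.

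\begin{lemma}\label{shuffle}
Suppose $D\ge0$. Fix ordered lists of at most $n^2$ horizontal and at most $n^2$ vertical jumps in $B$. The products along any two staircases carrying these lists differ by at most $K|\mu|(B)$. In particular, $\delta_L(B)\le K|\mu|(B)$.
\end{lemma}
\begin{proof}
Replace $h(t,r)$ by $h(t,y)+h(x,r)-h(x,y)$. By \eqref{box}, the error is at most $K|\mu|(B)$, and so is its total variation along a staircase. Now move all diagonal factors to the right. The jumps become
\[\se_k\big(\varphi_k(t)-\alpha_kh(t,y)+\alpha_kh(x,y)\big),\qquad \sff_k\big(\varphi_{n-k}(r)-\alpha_kh(x,r)\big),\]
so only their interleaving depends on the staircase. The two parameters add up to at most $-D_k(t,r)+K|\mu|(B)$. After lowering the first by $K|\mu|(B)$, relation \eqref{commute} makes the interleaving irrelevant.
\end{proof}

\begin{lemma}\label{add}
Suppose $D\ge0$ and $L\subset L'$. If all sub-boxes of $B$ are $L$-flat, they are all $L'$-flat.
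\end{lemma}
\begin{proof}
Flatness makes sense for any set of allowed jumps, and it passes to directed unions of such sets. So it suffices to allow one more jump, say a horizontal jump $(k,t)$. For $t\in[x,x']$, the new $\sH[x,x']$ is
\[\sup_{m\ge0}\ \sH[x,t]\,\big(\se_k(\varphi_k(t))\,\sH[t,t]\big)^m\,\sH[t,x'].\]
Vertical transport passes through each old factor $\sH$ by flatness. It commutes with $\se_k(\varphi_k(t))$ by \eqref{commute}, since $D_k(t,\cdot)\ge0$. For a vertical jump $(k,r)$, use instead that $\sff_k(\varphi_{n-k}(r))$ commutes with $\sE_r$.
\end{proof}

For a potential with densities, $\sH$, $\sV$ and $\sT$ are equivariant. For example,
\begin{equation}\label{equiv}
\sT(\gamma g,\gamma g')=\langle\sigma(\gamma,x)\rangle\,\sT(g,g')\,\langle-\sigma(\gamma,x')\rangle.
\end{equation}

\begin{lemma}\label{spectral}
Take a potential with densities for which all boxes are flat. Suppose that $g=(x,y)$ crosses the axis of $\gamma$ and $g\le\gamma g$. Let $M_i\in\SL_n\R$ be totally non-negative and tend to $\mathsf M=\sT(g,\gamma g)\langle\sigma(\gamma,x)\rangle$ at scale $R_i$. Then the ordered logarithms of the eigenvalues of $M_i$, divided by $R_i$, tend to $l(\gamma)$.
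\end{lemma}
\begin{proof}
The spectral radius of a non-negative matrix is comparable, with constants depending only on its size, to the largest geometric mean of its entries along a cycle. So the rescaled logarithm of the spectral radius of $\Lambda^kM_i$ tends to the growth rate of the largest entry of $\mathsf M^N$ on $k$-element sets. By flatness and \eqref{equiv},
\[\mathsf M^N=\sT(g,\gamma^Ng)\langle\sigma(\gamma^N,x)\rangle=\sH_y[x,\gamma^Nx]\,\langle\sigma(\gamma^N,x)\rangle\,\sV_x[y,\gamma^{-N}y].\]
The outer factors are bounded above, and their diagonals are bounded below, uniformly in $N$. Also $\sigma(\gamma^N,x)=Nl(\gamma)+O(1)$. The growth rate is therefore $\max_{|I|=k}l(\gamma)_I$, which is $\omega_kl(\gamma)$ by Lemma \ref{dominant}.
\end{proof}

\section{From representations to rate functions}
\subsection{Limits of positive configurations}
A \textbf{limit configuration} on a dense set $Z'\subset Z$ consists of numbers $R_i\to\infty$ and maps $\xi_i$ from $Z'$ to normed flags. On each finite subset, $\xi_i$ must be positive for large $i$, with the logarithms of the coordinates (P2) of size $O(R_i)$. We take rescaled limits along a fixed non-principal ultrafilter. The next lemma assumes no equivariance of the flags, and we will use it in both directions of Theorem \ref{main}.

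\begin{lemma}\label{limit}
Let $h=\lim h_i/R_i$ come from a limit configuration. Suppose that \eqref{box} holds on $Z'$ for some currents $\mu_k$.
\begin{enumerate}
\item After rescaling the norms, $h$ extends continuously to $\Gh$, and to $\G$ if there are no atoms.
\item When $h$ is continuous, there are upper semicontinuous functions $\varphi_k$, finite on a dense set, such that $E_y$ and $F_x$ tend to $\sE_y$ and $\sV_x$ on non-degenerate arcs. All boxes are flat, and \textup{(M)} and \textup{(S)} hold.
\end{enumerate}
\end{lemma}
\begin{proof}
For $y_1,y_2\in Z'$, the increments of $h(\cdot,y_1)-h(\cdot,y_2)$ are signed masses of boxes. So this function extends continuously to $C\setminus\{y_1,y_2\}$. Take a partition of unity $\chi_1,\chi_2$ on $\partial\Gamma$ with $\chi_j=0$ near $y_j$, and rescale by $-\sum\chi_jh(\cdot,y_j)$. Then each $h(\cdot,y)$ extends continuously, and \eqref{box} gives joint continuity. This proves (1). We prove (2) in five steps.

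\emph{Step 1: the densities.} Let $W_k(y;[x,x'])$ be the rescaled limit of $\log E_y[x,x']_{k+1,k}$. On a concatenation of arcs it is the maximum of its values on the pieces. Put $P=[k]$ and $P'=[k-1]\cup\{k+1\}$, and denote complements by a superscript $c$.

The real transport matrices satisfy the analogue of \eqref{flateq}. Its $(P',P)$ entry shows that this entry of horizontal transport is at least as large along $y$ as along $y'$. Its $(P^c,P'^c)$ entry gives the opposite inequality for that entry. Both corresponding minors of $E$ equal $E_{k+1,k}$. Accounting for the diagonal factors by \eqref{box}, we get
\begin{equation}\label{base}
\big|W_k(y;[x,x'])+\alpha_kh(x,y)-W_k(y';[x,x'])-\alpha_kh(x,y')\big|\le K|\mu|(B).
\end{equation}
For $t\in\partial\Gamma\setminus\{y\}$, define the germs
\[w_k(t,y)=\inf_{x<t<z}W_k(y;[x,z]),\qquad w^-_k(t,y)=\inf_{x<t}\ \sup_{x<z<t}W_k(y;[x,z]),\]
and define $w_k^+$ symmetrically. Then $w_k^\pm\le w_k$. By \eqref{base},
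\begin{equation}\label{density}
\varphi_k(t^\pm):=w^\pm_k(t,y)+\alpha_kh(t^\pm,y)
\end{equation}
does not depend on $y$. The next step shows that the two values agree for $t\in Z$.

\emph{Step 2: there are no isolated peaks.} Expand a minor of a product $E$ of elementary matrices as a sum over paths of subsets. The only step into $P$ is from $P'$, and the only step out of $P^c=N_{n-k}$ is to $P'^c$. Hence
\begin{equation}\label{last}
\begin{split}
E(N_k,P)&\le E(N_k,P')\,E_{k+1,k},\\
E(P^c,[n-k])&\le E_{k+1,k}\,E(P'^c,[n-k]).
\end{split}
\end{equation}
Let $x<z<z'<x'<y$. We have $E_y[x,z'](N_k,P)\ge E_y[x,z](N_k,P')\,E_y[z,z']_{k+1,k}$. Combine this and its mirror image with \eqref{last}, \eqref{corner} and \eqref{box} to obtain
\begin{align*}
W_k(y;[z,z'])&\le W_k(y;[x,z])+\mu_k([z,z']\times[y,x]),\\
W_k(y;[z,z'])&\le W_k(y;[z',x'])+\mu_k([z,z']\times[x',y]).
\end{align*}
Shrinking $[z,z']$ to $t$ gives, for every $k$,
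\begin{equation}\label{peak}
\begin{split}
w_k(t,y)&=w_k^-(t,y)\quad\text{if no atom $(t,r)$ has } y<r<t,\\
w_k(t,y)&=w_k^+(t,y)\quad\text{if no atom $(t,r)$ has } t<r<y.
\end{split}
\end{equation}
At least one case always applies, and both do if no atom ends at $t$. So $\varphi_k$ is well defined on $C$. It is upper semicontinuous by the definition of the germs.

\emph{Step 3: the transport.} Given finitely many horizontal jumps, choose disjoint short arcs near them, in the correct order, on which $W_k$ nearly attains the corresponding germs. This shows that the limit of $E_y[x,x']$ is at least $\sE_y[x,x']$.

For the reverse inequality, fix $\epsilon>0$. By compactness we can cut $[x,x']$ at points of $Z'$ into finitely many arcs $A$, each containing a point $t$ such that
\[W_k(y;A)\le\max(w_k(t,y),-1/\epsilon)+\epsilon\quad\text{for all }k.\]
A minor of $E_y$ on $A$ is at most a sum, over the possible sequences of steps, of products of subdiagonal entries. By \eqref{peak}, all the germs $w_k(t,y)$ are attained at a single lift of $t$. A path has at most $n^2$ steps in total, so letting $\epsilon\to0$ gives the inequality. The same argument applies to $F_x$.

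In particular $W_k(y;A)=\max_A(\varphi_k-\alpha_kh(\cdot,y))$. So $\varphi_k$ is finite on a dense set. At each point of $C$, it equals its upper limit from either side from which that point can be approached. Consequently every box is a limit of non-degenerate boxes with corners in $Z'$ along which $\sH$ and $\sV$ converge. These boxes are flat, so all boxes are flat.

\emph{Step 4: condition \textup{(M)}.} The $(P,P)$ entry on the left of \eqref{flateq} is $\omega_k(h(s)-h(g))$, since no jumps are possible. On the right, take the path which goes from $P$ to $I$ by vertical jumps at $y$ and returns by horizontal jumps at $x'$. It makes $m_j(I)$ jumps of type $j$ each way. By \eqref{box} its weight is
\[\omega_k(h(s)-h(g))-\mu(B)_I-\sum_jm_j(I)D_j(s).\]
This gives (M) at $s$. For $s'$, use the $(P^c,P^c)$ entry, and the path on the left which goes to $I^c$ by jumps at $x$ and returns by jumps at $y'$.

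\emph{Step 5: condition \textup{(S)}.} Suppose that $g_0$ has endpoints in $Z$ and $D_k(g_0)>0$. As $B$ shrinks to $g_0$, the $(P,P)$ entry of \eqref{flateq} tends to zero. A path on the right which jumps at all makes equally many horizontal and vertical jumps of each type, including type $k$. Since $D\ge0$ and $D_k$ is lower semicontinuous, its weight stays below a negative constant. So the path without jumps is optimal, which means $\mu_k(B)=0$. Thus $g_0\notin\supp\mu_k$.

Now let $B$ be the box of an atom, so that $g$ and $g'$ are its sides, and put $\theta=\mu(B)$. Let the base point in \eqref{peak} tend to the other endpoint of the atom, from each side in turn. We find that on each edge of $B$, the parameters in $\sE$ and $\sV$ are largest at the nested corner on that edge. Hence the paths of Step 4 include an optimal one. So, for each $k$ and each crossing corner, (M) is an equality for some $I$ of size $k$.

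The same comparison of parameters shows that $D_j$ is finite at all four corners or at none. Let $L$ be the set of $j$ for which it is finite. Write $\fa_L$ for the span of the coroots indexed by $L$, and $W_L$ for the group generated by their reflections. If $k\notin L$, equality forces $I=[k]$, so $\mu_k(B)=0$. Thus $\theta\in\fa_L$. Define $u,u',v\in\fa_L$ by
\[\alpha_ju=D_j(s),\qquad\alpha_ju'=D_j(s'),\qquad \alpha_jv=D_j(g)+D_j(g')\qquad(j\in L).\]
By \eqref{box}, $u+u'=\theta+v$. The equalities in (M) say that $\max_{I\in W_L[k]}(u-\theta)_I=\omega_ku$ for all $k$. So $u-\theta\in W_Lu$, and hence $2u\cdot\theta=\theta\cdot\theta$. The same holds for $u'$. Adding gives
\[0=v\cdot\theta=\sum_{k\in L}\mu_k(B)\big(D_k(g)+D_k(g')\big).\]
All terms are non-negative, so (S) follows.
\end{proof}

\subsection{Limits of Hitchin representations}
\begin{lemma}\label{necessity}
Every $l\in\Bd$ is the period function of a potential with a rate function.
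\end{lemma}
\begin{proof}
Let $l=\lim l_{\rho_i}/R_i$. By Bochi's inequality \cite{Boc03}, the joint spectral radius of a finite set of $n\times n$ matrices is at most $K$ times the largest $j$th root of the spectral radius of a product of $j\le K$ of them. Apply this to a symmetric generating set. Take a nearly extremal norm and its John ellipsoid. After conjugation, we get $\log\|\rho_i(\gamma)\|=O(R_i)$ for each $\gamma$.

Let $\xi_i$ be the flag maps. Give the flags at points outside $Z$ their Euclidean norms. On a finite set of such points, the coordinates (P2) are positive continuous semialgebraic functions on the closed semialgebraic set of Hitchin homomorphisms. Such functions and their reciprocals are polynomially bounded \cite[Proposition 2.6.2]{BCR98}. So their logarithms are $O(R_i)$.

Fix $y_0\notin Z$, and norm the flags at $x\in Z$ so that $h_i(x,y_0)=0$. The minors of $E_{y_0}[x,x']$ increase with the arc. Comparison with arcs whose endpoints are outside $Z$ shows that the non-trivial ones have logarithms $O(R_i)$ on every non-degenerate arc. By (P3), the same holds for all coordinates, so we have a limit configuration on $Z$.

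Let $\sigma_i(\gamma,x)$ be the cocycle defined by $\rho_i(\gamma)b(x,y)=\pm b(\gamma x,\gamma y)e^{\sigma_i(\gamma,x)}$. The pair $(h_i,\sigma_i)$ satisfies the symmetry and equivariance identities of a potential. Since $\sigma_i(\gamma,y_0)=O(R_i)$, these identities give $\sigma_i(\gamma,x)=O(R_i)$ for all $x$. Let $h$ and $\sigma$ be the rescaled limits on $Z$.

Applying $\omega_k$ to the left side of \eqref{box} gives an additive invariant function of boxes. It is non-negative, by the $([k],[k])$ entry of the real form of \eqref{flateq}. So it defines a current $\mu_k$, and agrees with $\mu_k$ because lines over $Z$ have no mass. Now apply Lemma \ref{limit}. Continuity of $h$ gives continuity of $\sigma$, and the functions \eqref{density} transform as densities. We have a potential with a rate function.

Finally, $\rho_i(\gamma)$ is conjugate to $\pm T_i(g,\gamma g)e^{\sigma_i(\gamma,x)}$. By Lemma \ref{spectral}, the period function is $l$.
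\end{proof}

\section{From rate functions to flat transport}
We keep the notation $\fa_L$, $W_L$. Let (M$_L$) denote the inequalities in (M) which involve only the $D_j$ with $j\in L$. These are the ones with $I\in W_L[k]$ for some $k$.

\begin{lemma}\label{reflect}
Suppose that $D\ge0$, that $\mu(B)\in\fa_L$, that $D_j(g)=D_j(g')=0$ for $j\in L$, and that \textup{(M$_L$)} holds at both crossing corners of $B$. Define $u,u'\in\fa_L$ by $\alpha_ju=D_j(s)$ and $\alpha_ju'=D_j(s')$ for $j\in L$. Then $-u'\in W_Lu$, and $B$ is $L$-flat.
\end{lemma}
\begin{proof}
By \eqref{box}, $u+u'=\mu(B)$. So (M$_L$) puts $-u'$ in the convex hull of $W_Lu$, and $-u$ in the convex hull of $W_Lu'$. The two vectors then have the same Euclidean norm, and $-u'\in W_Lu$.

Rescale so that, for $j\in L$, $\varphi_j$ vanishes at $x,x'$ and $\varphi_{n-j}$ vanishes at $y,y'$. This multiplies both sides of \eqref{flateq} by the same diagonal matrices. Now $h(g)$, $h(g')$, $h(s)-u$ and $h(s')-u'$ are $W_L$-invariant. On each edge of $B$ the parameters in $\sE$ and $\sV$ are values of $-D_j$. They are non-positive, and they vanish at the nested corner. So every possible transition along an edge has weight zero.

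Entries of \eqref{flateq} are finite only for $I,J$ in a common $W_L$-orbit $O$. On the left, the best path passes $s$ in the highest element of $O$, because $\alpha_ju\ge0$ for $j\in L$. On the right, it passes $s'$ in the lowest element. The two entries are therefore
\[\max_{I'\in O}\,(h(s)-h(g))_{I'}\qquad\text{and}\qquad\max_{I'\in O}\,(h(g')-h(s'))_{I'}.\]
By \eqref{box}, the two vectors here are $a+u$ and $a-u'$ for a single $W_L$-invariant vector $a$. So the maxima agree.
\end{proof}

Only part of (M) is needed for flatness. We isolate it for use in Section \ref{eliminate}.

\begin{definition}
Densities are \textbf{elastic} if $D\ge0$, condition (S) holds, and:
\begin{itemize}
\item[(E1)] for each atom $c$, (M$_{L_c}$) holds at both crossing corners of the box of $c$;
\item[(E2)] for each $L$, and almost every $(x,y)\in\bigcap_{k\in L}\supp\mu_k$ with respect to the non-atomic part of $|\mu|$, (M$_L$) holds at every crossing corner of the form $(\gamma x,y)$, $\gamma\in\Gamma$, of every box.
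\end{itemize}
\end{definition}
The densities of a rate function are elastic.

\begin{lemma}\label{flat}
For elastic densities, every box is flat.
\end{lemma}
\begin{proof}
We show by induction on $|L|$ that a box $B$ with $\mu(B)\in\fa_L$ is $L$-flat. For empty $L$ this is Lemma \ref{shuffle}. In general, let $A=\bigcap_{k\in L}\supp\mu_k$, and let $\nu$ be the restriction to $A$ of the non-atomic part of $|\mu|$. We first claim that
\begin{equation}\label{defect}
\delta_L(B')\le K\nu(B')\qquad\text{for every sub-box }B'\subset B.
\end{equation}
Cut $B'$ by a fine grid. A sufficiently small cell outside a given neighborhood of $A$ misses $\supp\mu_k$ for some $k\in L$. It is $L$-flat by induction and Lemma \ref{add}. We may also arrange that the boxes of any finite set of atoms are cells. These are $L$-flat by (E1) and Lemmas \ref{reflect} and \ref{add}, since their proper sub-boxes have no mass. Apply Lemma \ref{shuffle} to the remaining cells. Shrinking the neighborhood and exhausting the atoms gives \eqref{defect}.

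Next we cover $\nu$ by flat strips. Almost every $g_1=(x_1,y_1)\in B$, with respect to $\nu$, is interior to $B$, has endpoints in $Z$, and satisfies (E2). By Poincar\'e recurrence for the geodesic flow, it is also a limit of translates $g_2=\gamma g_1=(x_2,y_2)$ with $\gamma\ne1$. Condition (S) and lower semicontinuity give $D_k(g_1)=D_k(g_2)=0$ for $k\in L$. By (M$_L$), a sub-box of $B$ with $g_1$ or $g_2$ as a crossing corner has mass zero.

Say $x_1<x_2$, and consider the strip $[x_1,x_2]\times[y',y]$. Either it has no mass, or $y_2<y_1$ and all its mass lies in the box with nested corners $g_1,g_2$. The crossing corners of that box are $(\gamma x_1,y_1)$ and $\gamma(\gamma^{-1}x_1,y_1)$. So the box is $L$-flat by (E2) and Lemma \ref{reflect}. In both cases, Lemma \ref{shuffle} shows that the strip is $L$-flat.

The projection of $\nu|_B$ to $[x,x']$ has no atoms. Its distribution function carries it to Lebesgue measure, and Vitali's covering theorem applies. Thus finitely many disjoint $L$-flat strips carry all but $\epsilon$ of $\nu(B)$. Applying \eqref{defect} to the complementary strips gives $\delta_L(B)\le K\epsilon$.
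\end{proof}

\section{From flat transport to representations}
In this section we fix a potential with $l\ne0$ and elastic densities.

\subsection{A configuration of flags}
Put $\varphi=(\varphi_1,\dots,\varphi_{n-1})$. Choose a countable $\Gamma$-invariant set $Y\subset C$ containing $C\setminus Z$, such that each $x\notin Y$ is a limit from both sides of points $t\in Y$ with $\varphi(t)\to\varphi(x)$. To find $Y$, let $U$ run over a countable basis of $[-\infty,\infty)^{n-1}$. Include a countable dense subset of $\varphi^{-1}(U)$, and the countably many points which are isolated in $\varphi^{-1}(U)$ from one side.

Put $Z'=C\setminus Y$. On non-degenerate arcs with endpoints in $Z'$, the matrices $\sH$ and $\sV$ can be computed using only jumps in $Y$. They depend continuously on these endpoints.

\begin{lemma}\label{flags}
There is a limit configuration on $Z'$ in which $h_i/R_i$ tends to $h$, and $E_y$ and $F_x$ tend to $\sE_y$ and $\sV_x$ on non-degenerate arcs.
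\end{lemma}
\begin{proof}
We first show that \eqref{corner} holds up to a constant. For $x<z<y$ in $Z'$, define $c(x,z)\in\fa$ by
\[\sH_y[x,z](N_k,[k])=\omega_k\big(h(z,x)-c(x,z)\big).\]
The entry is finite because each $\varphi_j$ is finite on a dense set. Vertical jumps can neither leave $N_k$ nor enter $[k]$, so flatness shows that it does not depend on $y$. The function $c$ is continuous, and it is $\Gamma$-invariant by equivariance of $\sH$. Geodesics with dense orbit form a residual subset of $\G$, so one of them has endpoints in $Z'$. Hence $c$ is constant.

Fix $y_0\in Z'$ and cut the circle there. Enumerate $Y$, let $Y_i$ be its first $i$ points, and put $R_i=i$. Writing $\mathbf e_{k+1,k}$ for a matrix unit, define the ordered product
\[U_i(x)=\prod_{t\in Y_i,\ y_0<t<x}\exp\Big(\sum_k e^{R_i(\varphi_k(t)-\alpha_kh(t,y_0))}\,\mathbf e_{k+1,k}\Big).\]
Let $\xi_i(y_0)$ be the normed flag of the reversed standard basis. Let $\xi_i(x)$ be the normed flag of the columns of $U_i(x)e^{R_ih(x,y_0)}$. Then $E_{y_0}[x,z]=U_i(x)^{-1}U_i(z)$. Each minor is a sum of positive terms indexed by paths with jumps in $Y_i$, and the number of terms is polynomial in $i$. So $E_{y_0}[x,z]$ tends to $\sE_{y_0}[x,z]$. By (P1) and (P3), we have a limit configuration.

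Let $\tilde h=\lim h_i/R_i$. We have $\tilde h(x,y_0)=h(x,y_0)$, and \eqref{corner} gives
\[\tilde h(z,x)=h(z,x)-c\qquad\text{for }y_0<x<z.\]
One of the two arcs of any box avoids $y_0$, so the constants cancel in \eqref{box}. Thus Lemma \ref{limit} applies to $\tilde h$, with the given currents. The rescaling in that lemma is continuous away from $y_0$, so away from $y_0$ we may keep the present norms. Call the resulting functions $\tilde\varphi_k$ and $\tilde D_k$.

Here $W_k(y_0;A)=\max_A(\varphi_k-\alpha_kh(\cdot,y_0))$. So $\tilde\varphi_k(t^\pm)$ is the corresponding one-sided upper limit of $\varphi_k$, and is at most $\varphi_k(t^\pm)$. The two-sided germ is at least $\varphi_k-\alpha_kh(\cdot,y_0)$ at each lift of $t$. Hence equality holds on any side to which \eqref{peak} applies. Each side occurs for some choice of $y_0$, and the upper limits do not depend on $y_0$. So $\varphi_k$ equals its one-sided upper limits everywhere, and $\tilde\varphi_k=\varphi_k$ away from $y_0$.

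It follows that $\tilde D_k=D_k-\alpha_kc$ on the set of geodesics $(z,x)$ with $y_0<x<z$. The translates of this set cover $\G$, so it has positive $\mu_k$-mass by Lemma \ref{dominant}. Both $D$ and $\tilde D$ satisfy (S). Therefore $\alpha_kc=0$ for all $k$, and $\tilde h=h$.

Lemma \ref{limit} now applies without rescaling. Taking upper limits gives $\tilde\varphi=\varphi$ at $y_0$ too, so the limiting transport is the given one.
\end{proof}

\subsection{Gluing triangles}
The flags of Lemma \ref{flags} are equivariant only in the limit. We obtain exact equivariance by keeping finitely many triangles and their translates.

\begin{lemma}\label{realize}
There is a continuous path $\rho_R\in\Hit^n(S)$, $R\ge0$, with $l_{\rho_R}/R\to l$.
\end{lemma}
\begin{proof}
Fix a hyperbolic metric. Let $h^0,\sigma^0,T^0$ be the data of the corresponding Fuchsian point of $\Hit^n(S)$, with Euclidean norms on its smooth flag curve. Put
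\[h^R=Rh+h^0,\qquad \sigma^R=R\sigma+\sigma^0.\]

\emph{Step 1: the lamination.} There are uncountably many minimal geodesic laminations whose complementary regions are ideal triangles. Distinct ones have disjoint sets of leaf endpoints. So we can choose one whose lift $\lambda$ has $|\mu|(\lambda)=0$, and whose endpoints form a Lebesgue null subset of $Z'$. It has no isolated leaves, and two leaves share an endpoint only if they bound a common triangle.

Let $g\le g'$ be oriented leaves. Each triangle $\tau$ separating them has two sides $g_\tau\le g'_\tau$ which span a horizontal or vertical segment in $\Gh$. Let $\epsilon_\tau$ be the length of this segment, measured on the circle. Then $\sum\epsilon_\tau<\infty$.

A finite set $\mathcal F$ of these triangles leaves finitely many \emph{gaps}. Each gap is a pair of nested leaves, and so spans a box. As $\mathcal F$ increases, the union of these boxes decreases to a subset of $\lambda$. So their total mass and the total length of their edges tend to zero.

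Add up the horizontal increments of $h^R$ along a staircase containing the segments of $\mathcal F$. By \eqref{box}, these sums converge as $\mathcal F$ increases, independently of the staircases. Denote the limit by $a^R(g,g')=Ra(g,g')+a^0(g,g')$. It is additive along nested triples of leaves.

\emph{Step 2: the infinite product.} For a triangle $\tau$, let $f_\tau$ be the rescaled limits of the logarithms of its coordinates (P2) in Lemma \ref{flags}. By (P3) they are determined by $h$ and $\sE$, so they are equivariant for $\sigma$. Let $f^0_\tau$ be the Fuchsian logarithmic coordinates. Take the positive triple with logarithmic coordinates $Rf_\tau+f_\tau^0$. Its function $h$ is $h^R$.

Let $T^R_\tau$ be the transport matrix of this triple from $g_\tau$ to $g'_\tau$. Let $\sT_\tau$ be the matrix $\sH$ or $\sV$ of the same segment. By (P2) and Lemma \ref{flags},
\begin{equation}\label{compare}
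T^R_\tau(I,J)\asymp T^0_\tau(I,J)\,e^{R\sT_\tau(I,J)}\qquad(R\ge0).
\end{equation}
The ratio of the two sides is $\Gamma$-invariant, and there are finitely many orbits of triangles. So the constants are uniform in $\tau$ as well as $R$.

Define $T^R(g,g')$ as the limit over $\mathcal F$ of the ordered product of the factors $T^R_\tau$, for $\tau\in\mathcal F$, and $e^{a^R}$, for the gaps. To see that the limit exists, write the product as
\[\Big(\prod_{\tau\in\mathcal F}U^R_\tau\Big)e^{a^R(g,g')},\qquad U_\tau^R=e^{a^R(g,g_\tau)}\,T_\tau^R\,e^{-a^R(g,g'_\tau)}.\]
Each $U_\tau^R$ is unitriangular and totally non-negative. By \eqref{compare} and smoothness of $T^0$, its off-diagonal minors are at most a constant times $\epsilon_\tau e^{R\mathsf U_\tau(I,J)}$. Here $\mathsf U_\tau$ is its max-plus limit, which is bounded above uniformly in $\tau$. So the product converges, locally uniformly in $R$. At $R=0$ it is the Fuchsian transport, because the total length of the gaps tends to zero.

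\emph{Step 3: the representation.} The matrices $T^R$ are multiplicative along nested triples. They are compatible with the reversal rule in (P1), since the factors $T^R_\tau$ and $e^{a^R}$ are. On the sides of one triangle they come from a single triple of flags. Among any three leaves, either one separates the others, or some triangle has one of them on or beyond each of its sides. It follows that there are frames $\beta(g)\in\PGL_n\R$, unique up to left multiplication, with
\[\beta(g')=\beta(g)T^R(g,g'),\qquad \beta(y,x)=\beta(x,y)e^{-h^R(x,y)}w.\]
The frames $\beta(\gamma g)e^{\sigma^R(\gamma,x)}$ satisfy the same relations. So they equal $\rho_R(\gamma)\beta(g)$ for a unique $\rho_R(\gamma)$, and the cocycle identity makes $\rho_R$ a homomorphism. Normalize one frame to be the Fuchsian one. Then $\rho_R$ is continuous in $R$ and $\rho_0$ is Fuchsian. Hence every $\rho_R$ is Hitchin.

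\emph{Step 4: the lengths.} Let $\gamma\ne1$. Choose a leaf $g=(x,y)$ which crosses its axis and bounds no triangle, oriented so that $g\le g':=\gamma g$. All gaps between $g$ and $g'$ then span non-degenerate boxes. The matrix $\rho_R(\gamma)$ is conjugate to $T^R(g,g')e^{\sigma^R(\gamma,x)}$. By Lemma \ref{spectral}, it suffices to show that $T^R(g,g')$ tends to $\sT(g,g')$ at scale $R$.

Let $\sP(g,g')$ be the supremum over $\mathcal F$ of the max-plus products of the factors $\sT_\tau$ and $\langle a\rangle$. Expand the product of the $\Lambda^kU^R_\tau$ by separating each factor into the identity and its off-diagonal part. The bounds of Step 2 give
\[T^R(g,g')(I,J)\le \kappa\, e^{R\sP(g,g')(I,J)}\prod_\tau(1+\kappa\epsilon_\tau),\]
with $\kappa$ independent of $R$. Each finite product is a lower bound. So $T^R(g,g')$ tends to $\sP(g,g')$.

It remains to prove $\sP(g,g')=\sT(g,g')$. By flatness, $\sT(g,g')$ is the product of the $\sT_\tau$, for $\tau\in\mathcal F$, and the matrices $\sT$ of the gaps. On a gap, $\langle a\rangle\le\sT$, because $\langle a\rangle$ is a limit of products along staircases without jumps. This gives $\sP\le\sT$.

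Conversely, consider an entry of $\sT$ on a gap with box $B$. It is nearly attained by at most $n^2$ horizontal and $n^2$ vertical jumps at points of $Y$. No point of $Y$ is an endpoint of a leaf, so each jump can be placed on the segment of a triangle in the gap. Lemma \ref{shuffle} gives $\sP\ge\sT-K|\mu|(B)$ on this gap. Multiply over the gaps and triangles of $\mathcal F$. The total mass of the gaps tends to zero, so $\sP(g,g')\ge\sT(g,g')$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Eliminating the densities}\label{eliminate}
\subsection{Currents without atoms}
If there are no atoms, we rescale as in Lemma \ref{limit}(1), so that $h$ and $\sigma$ are continuous on $\G$ and $\Gamma\times\partial\Gamma$. Take a smooth compactly supported function $\chi$ on $\tilde S$ with $\sum_\gamma\chi(\gamma p)=1$, and put
\[\beta(p,x)=\sum_\gamma\chi(\gamma p)\sigma(\gamma,x).\]
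Then $\beta(\gamma p,\gamma x)=\beta(p,x)-\sigma(\gamma,x)$. So the derivative of $-\beta(\cdot,x)$ in the direction of $x$ is a continuous function $f:T^1S\to\fa$, whose integral over the closed geodesic of $\gamma$ is $l(\gamma)$. We define $l(\nu)$ by integrating $f$ against the flow-invariant measure of a current $\nu$. Weighted multicurves are dense in currents, so this is the unique continuous linear extension of $l$.

\begin{proof}[Proof of Theorem \ref{cone}]
\emph{Necessity.} Let $l\in\Bd$. The potential of Lemma \ref{necessity} has the given currents, so we may work with it. By \eqref{peak}, its densities are functions on $\partial\Gamma$. Dominance is Lemma \ref{dominant}.

The function $\varphi_k(x)-\alpha_k\beta(p,x)$ descends to $T^1S$. By (S) it is finite $\mu_k$-almost everywhere, and its derivative along the flow is $\alpha_kf$. Poincar\'e recurrence and Birkhoff's theorem give $\alpha_kl(\mu_k)=0$.

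To prove (M) for $\Delta$, it suffices to show $D_k\le\Delta_k$. For a positive triple $x<z<y$, the $(n-k)$-plane of the flag at $z$ is spanned by the first $n-k$ columns of $E=E_y[x,z]$. In the same basis, it is spanned by the last $n-k$ columns of $e^{h(x,y)}F_x[z,y]$. Comparing Pl\"ucker coordinates and using \eqref{last} gives
\[e^{\alpha_kh(x,y)}F_x[z,y]_{k,k+1}=\frac{E(P'^c,[n-k])}{E(P^c,[n-k])}\ge\frac1{E_{k+1,k}}.\]
In the limit,
\begin{equation}\label{collar}
\max_{[x,z]}\big(\varphi_k-\alpha_kh(\cdot,y)\big)+\max_{[z,y]}\big(\varphi_{n-k}-\alpha_kh(x,\cdot)\big)+\alpha_kh(x,y)\ge0.
\end{equation}
By upper semicontinuity this holds for all triples in $\partial\Gamma$.

Let $(x,y)$ be the axis of a long element $\gamma$, close to a given geodesic $g$. Choose $z$ close to $y$ with $\gamma z$ close to $x$. Replacing $[x,z]$ by $[x,\gamma z]$ lowers the first term of \eqref{collar} by $\alpha_kl(\gamma)$. So some $(t,r)\in[x,\gamma z]\times[z,y]$ has $D_k(t,r)\le\alpha_kl(\gamma)+o(1)$. Lower semicontinuity gives $D_k(g)\le\Delta_k(g)$.

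\emph{Sufficiency.} We construct elastic densities. First we show that $\Delta_k=0$ on $\supp\mu_k$. Dominance gives $\alpha_kl(\nu)\ge0$ for every current $\nu$. So by \eqref{quadric}, $\alpha_kf$ has mean zero on almost every ergodic component of $\mu_k$. Atkinson's recurrence theorem \cite{Atk76} then provides arbitrarily long orbit segments which start and end in any given set of positive measure, and on which the integral of $\alpha_kf$ is arbitrarily small. Take a small neighborhood of a vector tangent to $g\in\supp\mu_k$. Such a segment determines a long element $\gamma$ with axis near $g$. By \eqref{cocycle}, the integral differs from $\alpha_kl(\gamma)$ by $o(1)$. Hence $\Delta_k(g)=0$.

Fix $k$. Allow two kinds of moves on $\partial\Gamma$:
\begin{itemize}
\item from $x$ to $\gamma x$, at cost $-\alpha_k\sigma(\gamma,x)$;
\item from $x$ to $z$, at cost $\alpha_k(h(z,y)-h(x,y))$, if $(x,y)\in\supp\mu_k$ and $z\ne y$.
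\end{itemize}
To a move of the first kind associate the element $\gamma^{-1}$. To one of the second kind associate long elements $\eta_N$ whose axes tend to $(x,y)$, with $\alpha_kl(\eta_N)\to0$. If $z_N\to z$, then $\eta_Nz_N\to x$, and by \eqref{cocycle}, $\alpha_k\sigma(\eta_N,z_N)$ tends to the cost.

Consider a closed chain containing a move of the second kind. The product of the associated elements has an attracting fixed point tending to the starting point. By the cocycle identity, its value of $\alpha_kl$ tends to the total cost. So the total cost is non-negative.

Choose $(x_0,y_0)\in\supp\mu_k$ with $x_0\in Z$. This is possible because $\mu_k\ne0$, by dominance and the proof of Lemma \ref{dominant}. Let $\phi_k(z)$ be the infimum of the costs of chains from $x_0$ to $z$. Then $\phi_k<\infty$, $\phi_k(x_0)=0$, and $\phi_k$ transforms as a density. It is finite at forward endpoints of $\supp\mu_k$, since $x_0$ can be reached from these.

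By equivariance, moves of the first kind can be shifted to the start of a chain. So we may assume that chains end with a move of the second kind. Thus $\phi_k$ is an infimum of continuous functions with open domains, and is upper semicontinuous. So is
\[\psi_k(y)=\inf_{z\ne y}\big(\alpha_kh(z,y)-\phi_k(z)\big).\]
We have $\phi_k(x)+\psi_k(y)\le\alpha_kh(x,y)$, with equality on $\supp\mu_k$. Put $\varphi_k=(\phi_k+\psi_{n-k})/2$. Since $\mu_{n-k}$ is the reverse of $\mu_k$, these are densities with $D_k\ge0$ and $D_k=0$ on $\supp\mu_k$.

Condition (E1) is empty. For (E2), let $(x,y)\in\supp\mu_k$ and $\gamma x\ne y$, and take $\eta_N$ as above. The elements $\gamma\eta_N$ are long, and their axes tend to $(\gamma x,y)$. Moreover,
\[\lim_N\alpha_kl(\gamma\eta_N)=\alpha_k\big(\sigma(\gamma,x)+h(\gamma x,y)-h(x,y)\big)=D_k(\gamma x,y).\]
So $\Delta_k(\gamma x,y)\le D_k(\gamma x,y)$, and (M) for $\Delta$ implies (E2). Lemma \ref{realize} gives $l\in\Bd$.
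\end{proof}

\subsection{Multicurves}
\begin{proof}[Proof of Theorem \ref{multi}]
Given a rate function, restrict its densities to the endpoints of atoms. Conditions (1) and (2) follow from (M) and (S). On the box of an atom $c$, Lemma \ref{reflect} gives $-u'\in W_{L_c}u$. Both $u$ and $u'$ are dominant for $L_c$, so this is equivalent to (3).

Conversely, take a solution of (1)--(3), and extend each $\varphi_k$ by $-\infty$. Condition (1), applied with the backward endpoints of two different atoms, shows that $\varphi_k$ is bounded above. Replace it by its upper semicontinuous envelope. Equivariance and $D\ge0$ persist, by continuity of $\sigma$ and $h$. The prescribed values do not increase, since by (2) an increase would make $D_k$ negative on a side of an atom.

So (S) holds. Condition (3) gives $u-\mu(B)=-u'\in W_{L_c}u$ on the box $B$ of $c$, and likewise with $u,u'$ exchanged. This implies (E1), and (E2) is empty. The densities are elastic, and Lemma \ref{realize} applies.
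\end{proof}

\end{document}
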